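\documentclass[12pt,letterpaper]{article}
\usepackage{fullpage,mathtools,amssymb,amsthm}
\let\eps\varepsilon
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{A Near-Linear Bound for Levels in Line Arrangements\\ and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every level in an arrangement of $n$ lines in the plane has complexity $O_\eps(n^{1+\eps})$, for every $\eps>0$. It follows that $n$ points in the plane have $O_\eps(nk^\eps)$ $k$-sets and, in general position, $O_\eps(n^{1+\eps})$ halving lines. This confirms a 1973 conjecture of Erd\H{o}s, Lov\'asz, Simmons and Straus. The best previous bound was $O(n^{4/3-c})$ for an unspecified $c>0$. The proof cuts a nearly extremal level into a hierarchy of smaller levels and follows a random vertex down the hierarchy. A martingale argument shows that, at most scales, the distribution of this vertex is almost invariant under a vertical translation, and this is incompatible with the size of the hierarchy. We also obtain near-optimal bounds for several consecutive levels, and for a level in an arrangement of segments.
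\end{abstract}

\section{Introduction}

Let $S$ be a set of $n$ non-vertical lines in $\RR^2$, no two parallel and no three concurrent. The \emph{level} of a point is the number of lines of $S$ passing strictly below it. The \emph{$k$-level} of the arrangement of $S$ is the closure of the set of points of level $k$ on the lines of $S$. It is a polygonal chain, and its \emph{complexity} is its number of edges. The same definitions make sense for segments and for curves. The $k$-level problem asks how large this complexity can be.

Lov\'asz~\cite{Lov} and Erd\H{o}s, Lov\'asz, Simmons and Straus~\cite{ELSS} studied the problem in its dual form. They proved the bounds $O(n^{3/2})$ and $\Omega(n\log n)$, and it was conjectured in~\cite{ELSS} that the truth is $O(n^{1+\eps})$ for every $\eps>0$. After a slight improvement by Pach, Steiger and Szemer\'edi~\cite{PSS}, Dey~\cite{Dey} obtained $O(n^{4/3})$. A recent preprint of OpenAI~\cite{OAI} lowers the exponent to $4/3-c$, for a non-explicit $c>0$. The best published lower bound is $ne^{\Omega(\sqrt{\log n})}$, due to T\'oth~\cite{Toth}; see also~\cite{Niv}.

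Much of the work on levels of curves proceeds by reduction to the case of lines. One cuts the curves into pseudo-segments and applies Chan's extension~\cite{Ch} of Dey's theorem. In this way Sharir and Zahl~\cite{SZ} obtained the bound $O(n^{5/3}\log^{O(1)}n)$ for algebraic curves of bounded degree. For parabolas better bounds are known; see Chan~\cite{Ch2} and Chan and Zheng~\cite{CZ}. Here we return to the case on which these results are modelled, and determine its exponent.

\begin{theorem}[Complexity of a level]\label{thm:level}
For every $\eps>0$, the $k$-level in an arrangement of $n$ lines has complexity $O_\eps(n(k+1)^\eps)$.
\end{theorem}

Our argument has to treat many levels at once, and it gives the following statement.

\begin{theorem}[Consecutive levels]\label{thm:thick}
Let $1\le w\le n$. For every $\eps>0$, any $w$ consecutive levels in an arrangement of $n$ lines have $O_\eps(nw(n/w)^\eps)$ vertices in total.
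\end{theorem}

\subsection{Halving lines and $k$-sets}

A \emph{$k$-set} of a finite planar set is a subset of size $k$ that a line strictly separates from the other points. A \emph{halving line} passes through two of the points and has equally many points on each side.

\begin{theorem}[The planar $k$-set problem]\label{thm:ksets}
For every $\eps>0$ and $k\ge1$, a set of $n$ points in the plane has $O_\eps(nk^\eps)$ $k$-sets. If no three of the points are collinear, it has $O_\eps(n^{1+\eps})$ halving lines.
\end{theorem}

By T\'oth's construction, the factor $n^\eps$ cannot be replaced by a power of $\log n$.

\subsection{Levels in arrangements of segments}

The power saving in~\cite{OAI} is stated only for full lines. Our bound extends to segments, and hence to graphs of piecewise linear functions with $n$ pieces in total.

\begin{theorem}[Levels of segments]\label{thm:segments}
For every $\eps>0$, each level in an arrangement of $n$ segments in general position has complexity $O_\eps(n^{1+\eps})$.
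\end{theorem}

\subsection{Outline of the proof}

Suppose that the true exponent is $\alpha>1$. In Section~\ref{sec:cut} we cut a level into about $R^\alpha$ pieces, each involving a $1/R$ fraction of the lines, where $R$ is a large constant. Almost all of the cutting is done by vertical lines. Iterating gives a tree.

In Section~\ref{sec:random} we choose a random vertex of a nearly extremal example, with abscissa $t$, on a line of slope $a$. Since $\alpha>1$, a typical line takes part in many pieces, so at many scales we can change $t$ and keep the line. Extremality forces the lines in a piece to cross each other, so at many scales we can also change $a$ and almost keep the point.

Changing $t$, changing $a$, and then undoing the two changes in the same order translates the vertex vertically by $\Delta t\,\Delta a$. In Section~\ref{sec:flat} we show that for most pairs of scales this operation almost preserves the distribution of the vertex. So near a typical line there is an evenly spread family of almost parallel lines, with about as many members as the tree has leaves. Each member takes part in many leaves, while a leaf accounts for few members. This is the desired contradiction.

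Several ingredients have precedents. The tokens in Lemma~\ref{lem:tokens} trace the concave chains of~\cite{AACS,Dey}. Recursing on intervals with few active lines is the framework of~\cite{OAI}, and the use of a band of neighboring levels is in the spirit of~\cite{Ch2}. Light halves come from the heavy path decomposition~\cite{ST}. The principle that approximate translation invariance forces uniformity at most scales underlies Hochman's inverse theorem~\cite{Hoch}; related multiscale projection theorems appear in~\cite{HS,Orp,Wu}. We do not use the theorems of these papers.

\section{Cutting a level into small pieces}\label{sec:cut}

We use coordinates $(t,y)$ and regard a line as a function $z(t)=at+b$. After a small perturbation, distinct vertices have distinct abscissae. The \emph{rank} of a line at $t$ is its position from the bottom, starting with $1$.

\subsection{Instances}

\begin{definition}
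An \emph{instance} $X=(S,I,k)$ consists of a finite set $S$ of lines in general position, a bounded open interval $I$, and a step function $k\colon I\to\{0,\dots,|S|\}$ with finitely many jumps, each of size one. No vertex lies over a jump or over an endpoint of $I$. The \emph{cost} of $X$ is $|S|$ plus the number of jumps. The lowest $k(t)$ lines are \emph{marked} at $t$.

A vertex over $t\in I$ that exchanges ranks $i$ and $i+1$ has \emph{offset} $i-k(t)$. It is a \emph{switch} if its offset is $0$. For real $w\ge1$, it is a \emph{$w$-vertex} if its offset has absolute value less than $w$. We write $V_w(X)$ for the number of $w$-vertices.
\end{definition}

The \emph{restriction} of $X$ to $S'\subset S$ and $I'\subset I$ is $(S',I',k')$, where $k'(t)$ counts the marked lines in $S'$. We take $I'=I$ if no interval is mentioned. A jump of $k'$ comes either from a jump of $k$ that marks or unmarks a line of $S'$, or from a switch with exactly one line in $S'$. A $w$-vertex over $I'$ with both lines in $S'$ is a $w$-vertex of the restriction.

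Let $f(R)$ be the supremum of $V_w(X)/w^2$ over all $w\ge1$ and all instances of cost at most $Rw$. The function $f$ is non-decreasing and $f(R)\le R^2$. Put
\[
\alpha=\limsup_{R\to\infty}\frac{\log f(R)}{\log R}.
\]
Then $f(R)=O_\eta(R^{\alpha+\eta})$ for $R\ge1$ and every $\eta>0$. All our results follow from the next theorem.

\begin{theorem}\label{thm:main}
We have $\alpha\le1$.
\end{theorem}

Until the end of Section~\ref{sec:flat} we assume, for a contradiction, that $\alpha=1+\beta$ with $0<\beta\le1$.

Suppose that $X$ has cost at most $c$ and at most $m$ lines, where $m\ge w$. Cutting $I$ into at most $1+c/m$ intervals with at most $2m$ jumps each, we get
\begin{equation}\label{eq:fewlines}
V_w(X)=O_\eta\big((1+c/m)(m/w)^{\alpha+\eta}w^2\big).
\end{equation}

\subsection{Rectangles and cells}

The \emph{left rank} and \emph{right rank} of a line are its ranks at the two endpoints of $I$. A \emph{rectangle} is the set of lines whose left and right ranks lie in two given intervals. Disjoint rectangles are \emph{stacked} if lines from different rectangles never cross over $I$.

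\begin{lemma}\label{lem:tokens}
Let $X$ have cost at most $c$, and consider one rectangle, or a family of stacked rectangles. The restrictions to these rectangles have total cost at most $3c$. Only $O(wc)$ of the $w$-vertices have exactly one line in some rectangle of the family.
\end{lemma}

\begin{proof}
Sweep $I$ from left to right. Put a token on each line that is marked initially or becomes marked at a jump. Remove a token when its line is unmarked at a jump. At a switch, pass the token to the newly marked line. At most $c$ tokens are used.

Each move increases the left rank and decreases the right rank of the line holding the token. Hence a token visits at most one of the rectangles, and enters and leaves it at most once. So at most $2c$ switches enter or leave a rectangle, which gives the bound on the cost. For the last claim, apply the same argument to $k+d$, truncated to $[0,|S|]$, for each integer $d$ with $|d|<w$.
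\end{proof}

Given an integer $r\le c$, divide $S$ by left rank into $r$ \emph{rows}, and by right rank into $r$ \emph{columns}, each with at most $2c/r$ lines. A \emph{cell} is the intersection of a row and a column. Two cells \emph{cross} if one has a strictly higher row and a strictly lower column than the other. In that case every line of one crosses every line of the other over $I$, and all slopes in one are smaller than all slopes in the other. A family of cells is \emph{non-crossing} if no two of them cross.

\begin{lemma}\label{lem:noncrossing}
Let $X$ have cost at most $c=Rw$, and let $r\le R$. The number of $w$-vertices that have a line in a given non-crossing family of cells is $O_\eta(r^{-\beta}R^{\alpha+\eta}w^2)$.
\end{lemma}

\begin{proof}
For each row $i$ used by the family, let $u_i$ and $v_i$ be the first and last columns used in that row. Then $v_i\le u_{i'}$ for $i<i'$. The rectangles $\{i\}\times[u_i,v_i-1]$ are therefore stacked. For each column $v$, take also the smallest block of cells containing all the cells $(i,v_i)$ with $v_i=v$. These rectangles are stacked too.

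The two families cover the given cells. They consist of at most $2r$ rectangles with at most $m=2c/r$ lines each, and their total cost is at most $6c$. Summing~\eqref{eq:fewlines} gives the stated bound for the vertices with both lines in one rectangle. By Lemma~\ref{lem:tokens} there are $O(Rw^2)$ other vertices to count, and $R\le r^{-\beta}R^\alpha$.
\end{proof}

The next lemma does not use the assumption $\alpha>1$.

\begin{lemma}[Vertical cuts]\label{lem:cut}
Let $X$ have cost at most $c$, let $S'$ be a rectangle, and let $v$ be the number of $6w$-vertices that have a line in $S'$. Then $I$ can be cut into $O(1+v/w^2+c/w)$ intervals $I'$ with the following property. Let $S''$ consist of the lines of $S'$ whose rank differs from $k(t)$ by less than $w+1$ for some $t\in I'$. Then the restriction to $S''$ and $I'$ has cost at most $13w$.
\end{lemma}

Note that every $w$-vertex over $I'$ with both lines in $S'$ has both lines in $S''$.

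\begin{proof}
Cut $I$ so that each interval has at most $w^2$ of the $v$ vertices, at most $w$ jumps, and at most $w$ switches with exactly one line in $S'$. By Lemma~\ref{lem:tokens}, the number of intervals is as claimed. Each restriction then has at most $2w$ jumps.

At the left end of $I'$, at most $9w$ lines have rank within $4w$ of $k$. For any other line of $S''$, the distance between its rank and $k$ falls from $\lfloor4w\rfloor+1$ to less than $2w$. This takes more than $2w$ unit steps. At most $w$ of them are caused by jumps, and the others are $6w$-vertices on the line. Hence there are at most $2w$ such lines, and $|S''|\le11w$.
\end{proof}

\subsection{Pairwise crossing lines}

\begin{lemma}\label{lem:clique}
For every $N\ge1$ and $0<\kappa<1$ there is $\delta>0$ such that the following holds for large $R$. If $X$ has cost at most $c=Rw$ and $V_w(X)\ge R^{\alpha-\delta}w^2$, then $S$ contains $N$ disjoint sets of at least $cR^{-\kappa}$ lines each, such that any two lines from different sets cross over $I$.
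\end{lemma}

\begin{proof}
Form the cells with $r=\lceil R^{3\delta/\beta}\rceil$. Call a cell rich if its restriction has at least $R^{\alpha-8\delta/\beta}w^2$ $w$-vertices. The cells that are not rich contain $O(R^{\alpha-2\delta}w^2)$ $w$-vertices in total. By Lemma~\ref{lem:tokens}, $O(r^2Rw^2)$ of the $w$-vertices have their lines in different cells. By Lemma~\ref{lem:noncrossing}, a non-crossing family accounts for $O_\delta(R^{\alpha-2\delta}w^2)$ of them. If $\delta$ is small, all three quantities are $o(V_w(X))$, so two rich cells cross.

Set one of these two cells aside and repeat the argument in the other, with $8\delta/\beta$ in place of $\delta$. After $N$ rounds we have $N$ sets that cross each other completely. Their restrictions have cost at most $3^Nc$ and at least $R^{\alpha-(8/\beta)^N\delta}w^2$ $w$-vertices. By~\eqref{eq:fewlines}, such a restriction with fewer than $cR^{-\kappa}$ lines would have $O_{N,\eta}(R^{\alpha-\kappa\beta+\eta}w^2)$ $w$-vertices. This is impossible if $\delta$ and $\eta$ are small.
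\end{proof}

The following lemma shows that intervals carrying such lines cannot accumulate geometrically at a point in large numbers. Its proof is independent of the rest of the paper and is given in Appendix~\ref{app}.

\begin{lemma}\label{lem:lacunary}
For every $\kappa>0$ there is $N$ such that the following holds for all $\eps>0$. Let $Z$ be a set of $n$ lines with distinct slopes, and let $t_0\in\RR$. Consider pairwise disjoint bounded open intervals $I$ that avoid $t_0$ and satisfy $|I|\ge\eps\dist(t_0,I)$. If over each of them some $N$ lines of $Z$ cross pairwise, then the number of intervals is $O_{\kappa,\eps}(n^{1+\kappa})$.
\end{lemma}

\subsection{One step of the decomposition}

Fix $0<\kappa<\beta/8$ and a large $R$. Let $X$ have cost at most $c$, where $c\ge13R$. Form the cells with $r=\lceil R^\kappa\rceil$, and apply Lemma~\ref{lem:cut} to each cell with $w=c/(13R)$. The resulting restrictions are the \emph{children} of $X$. They have cost at most $c/R$, and we use this bound when forming their own children. By Lemma~\ref{lem:tokens}, if $1\le w_0\le w$ then all but $O(r^2w_0c)$ of the $w_0$-vertices of $X$ are $w_0$-vertices of a child.

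Given $\eps>0$, a child with interval $I'$ is \emph{central} if $|I'|\le\eps\dist(I',\partial I)$. Given $\kappa'>0$, an instance is \emph{poor} if it has at most $R^{\alpha-\kappa'}$ children.

\begin{lemma}\label{lem:step}
There is $\kappa'\in(0,\kappa\beta/2)$ such that the following holds for all $\eps>0$, all $0<\eta<\kappa'$, all sufficiently large $R$, and all $c\ge13R^2$.
\begin{enumerate}
\item[(i)] $X$ has at most $R^{\alpha+\eta}\le R^3$ children.
\item[(ii)] A non-crossing family of cells produces at most $R^{\alpha-\kappa'}$ children.
\item[(iii)] At most $R^{\alpha-\kappa'}$ children are neither poor nor central.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof implicit constants may depend on $\beta,\kappa,\eps,\eta$. The number of children is
\begin{equation}\label{eq:children}
O\big(V_{6w}(X)/w^2+r^2R\big),
\end{equation}
which gives (i). In the same way, Lemma~\ref{lem:noncrossing} bounds the number in (ii) by $O(R^{\alpha-\kappa\beta+\eta}+r^2R)$.

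For (iii), take $N$ from Lemma~\ref{lem:lacunary}, take $\delta$ from Lemma~\ref{lem:clique}, and let $\kappa'<\delta/2$. By~\eqref{eq:children}, Lemma~\ref{lem:clique} applies to every child that is not poor. It gives $N$ mutually crossing sets of $\Omega(cR^{-1-\kappa})$ lines each. Sample the lines of $S$ independently with probability $\min(1,R^{1+2\kappa}/c)$. There are $O(R^3)$ sets, and each is missed with probability at most $e^{-\Omega(R^\kappa)}$. So some set $Z$ of $O(R^{1+2\kappa})$ lines meets all of them.

The children from one cell have disjoint intervals. Apply Lemma~\ref{lem:lacunary} for each cell and each endpoint $t_0$ of $I$. The number in (iii) is then $O(r^2R^{(1+2\kappa)(1+\kappa)})=O(R^{1+6\kappa})$, which is at most $R^{\alpha-\kappa'}$.
\end{proof}

\section{Following a random vertex}\label{sec:random}

We use constants chosen in the order
\[
\eps,\ \kappa,\ \kappa',\ g,\ \eta,\ R,\ K,\ Q,\ \lambda,\ G,\ \Lambda,\ \zeta,\ D,\ L.
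\]
Here $\eps$ is small in terms of $\beta$, $\kappa\le\eps$, $\kappa'$ is given by Lemma~\ref{lem:step}, and $g=\lceil100/\kappa'\rceil$. The constants $\eta,\lambda,\zeta$ are sufficiently small, and the remaining ones sufficiently large, in terms of their predecessors. We put $M=R^{22}$. In this section and the next, \emph{implicit constants depend only on $\beta$}.

\subsection{The tree}

By the definition of $\alpha$ and the monotonicity of $f$, for arbitrarily large integers $L'$ there are $w\ge1$ and an instance of cost at most $R^{L'}w$ with at least $R^{(\alpha-\eta)L'}w^2$ $w$-vertices. Let $L$ be an integer with
\[
(1+4\eta/\beta)L\le L'\le(1+5\eta/\beta)L.
\]
We may require $L$ to be divisible by any prescribed integer. Taking children $L$ times gives a tree whose nodes at depth $j$ have cost at most $R^{L'-j}w$. Write $S(X)$ and $I(X)$ for the lines and the interval of a node $X$, and $J(X)$ for the convex hull of its slopes. The construction has two properties that we use repeatedly.
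\begin{enumerate}
\item[(T1)] The nodes of a given depth that contain a given line have disjoint intervals.
\item[(T2)] A node is determined by any point of its interval together with the positions (row and column) of the cells used on the path leading to it.
\end{enumerate}

The number of $w$-vertices of the root that do not reach a leaf is at most
\[
\sum_{j<L}R^{(\alpha+\eta)j}\,O(r^2R^{L'-j}w^2)=O\big(r^2R^{L'+(\beta+\eta)L}w^2\big).
\]
Since $(\beta-\eta)L'\ge(\beta+2\eta)L$, at least half of the $w$-vertices reach a leaf. Represent each of these by its \emph{flag} $(t,z)$, where $t$ is its abscissa and $z$ is its line of larger slope. We write $a$ for the slope of $z$. Let $\nu$ be the uniform probability measure on the flags. Each flag determines a path $X_0,X_1,\dots,X_L$, and we identify a node with the set of flags passing through it.

A leaf has at most $R^{L'-L}w$ lines, so it contains at most $R^{2(L'-L)}w^2$ flags, and at most $R^{L'-L}w$ flags on any one line. The lines carrying fewer than $R^{(\beta-2\eta)L'}w$ flags have total mass $o(1)$ as $L\to\infty$. Hence
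\begin{equation}\label{eq:leaves}
\nu(X_L)\le R^{-(\alpha-O(\eta))L},\qquad \nu(X_L\mid z)\le R^{-(\beta-O(\eta))L},
\end{equation}
where the first bound always holds and the second holds with probability $1-o(1)$.

\begin{definition}
Fix a flag $(t,z)$. Step $j$ is \emph{active} if $\nu(X_{j+1}\mid X_j,z)\le R^{-\beta/4}$. It is \emph{regular} if
\begin{enumerate}
\item[(R1)] $\nu(X_{j+1}\mid X_j)\le R^{-\alpha+\kappa'/2}$;
\item[(R2)] $X_{j+1}$ is a central child of $X_j$;
\item[(R3)] the cell of $X_j$ containing $z$ crosses a nonempty cell of smaller slopes and a nonempty cell of larger slopes.
\end{enumerate}
Step $j$ is \emph{useful} if it is active, steps $j-1,\dots,j+g$ exist and are regular, and some flag with the same $z$ and $X_j$, but a different $X_{j+1}$, is regular at steps $j+1$ and $j+2$.
\end{definition}

\begin{lemma}\label{lem:useful}
The expected number of useful steps is at least $\beta L/6$.
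\end{lemma}

\begin{proof}
Let $\xi_j=-\log_R\nu(X_{j+1}\mid X_j)$. By Lemma~\ref{lem:step}(i), the probability that $\xi_j>\alpha+\eta+x$ is at most $R^{-x}$, so $\EE(\xi_j-\alpha-\eta)^+\le1/\ln R$. Together with~\eqref{eq:leaves} this gives
\[
\EE\sum_j(\alpha+\eta-\xi_j)^+=O(\eta+1/\ln R)L.
\]
Thus (R1) fails for an expected fraction $O(\eta+1/\ln R)/\kappa'$ of the steps.

Given $X_j$ and any set of at most $R^{\alpha-\kappa'}$ children, the probability of moving to one of them while satisfying (R1) is at most $R^{-\kappa'/2}$. Apply this to all the children of a poor node, and then to the children in Lemma~\ref{lem:step}(iii). It follows that poor nodes are rarely visited and that (R2) rarely fails. The nonempty cells violating (R3) form two non-crossing families, so (R3) rarely fails either, by Lemma~\ref{lem:step}(ii). Altogether, the expected fraction of irregular steps can be made smaller than $\beta/(100(g+2))$.

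Now let $\xi'_j=-\log_R\nu(X_{j+1}\mid X_j,z)$. As above, $\EE(\xi'_j-3)^+\le1/\ln R$. Also
\[
\xi'_j\le\beta/4+3\cdot\mathbf 1[j\text{ is active}]+(\xi'_j-3)^+.
\]
By~\eqref{eq:leaves}, the expected number of active steps is at least $\beta L/5$. Finally, given $X_j$ and $z$, the flags that violate only the last condition for usefulness all pass through the same child. They are active at step $j$, so their conditional mass is at most $R^{-\beta/4}$.
\end{proof}

\subsection{Passing to a subtree}

Useful steps might occur in bursts separated by long gaps. We pass to a range of depths in which they are evenly distributed.

\begin{lemma}\label{lem:window}
We can choose $G$, a multiple $D$ of $G$, the depth $L$, and a node $X$ with the following property. Divide the $D$ steps below $X$ into \emph{blocks} of $G$ steps. With probability at least $\beta/24$ conditional on $X$, all but an $O(\eps)$ fraction of the blocks contain at least $\beta G/24$ useful steps. Here $G$ can be taken arbitrarily large, and $D$ larger than any prescribed function of $G$.
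\end{lemma}

\begin{proof}
Let $m=\lceil24/(\beta\eps)\rceil$. Choose a rapidly increasing sequence $G_0,\dots,G_m$, each term dividing the next, and let $G_m$ divide $L$. Choose a random flag and a uniformly random step. Divide the $L$ steps into consecutive groups of length $G_i$, and let $d_i$ be the fraction of useful steps in the group containing the chosen step.

The $d_i$ form a reverse martingale with values in $[0,1]$. Hence $\EE(d_i-d_{i+1})^2\le1/m$ for some $i$. Put $G=G_i$ and $D=G_{i+1}$. By Lemma~\ref{lem:useful}, $d_{i+1}\ge\beta/12$ with probability at least $\beta/12$. By Markov's inequality, the average of $(d_i-d_{i+1})^2$ over the group of length $D$ exceeds $\eps$ with probability at most $\beta/24$. If the first event occurs and the second does not, the blocks of that group have the required property. Now fix the group, and the node at its beginning, by averaging.
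\end{proof}

From now on $\nu$ is conditioned on this node, which we rename $X_0$, and depths are counted from it. Conditional probabilities given a node of the subtree are unchanged. We consider only useful steps $j$ with $1\le j<D$. Let $\mathcal E_0$ be the event in Lemma~\ref{lem:window}. Its flags have $\Omega(D)$ active steps, so
\begin{equation}\label{eq:active}
\nu(X_D\mid z)\le R^{-\Omega(D)}\qquad\text{on }\mathcal E_0.
\end{equation}

\subsection{Cores}

For each step $j$ we define two parallel structures, one for the coordinate $t$ and one for the slope $a$. In each, the flags are divided into \emph{classes}. The flags of a class for which step $j$ is useful are divided into \emph{cores}. Each core has a \emph{span}, an interval containing the relevant coordinate of all its flags. Certain pairs of cores in a class are \emph{adjacent}.

\paragraph{The coordinate $t$.}
A class consists of the flags with given $X_j$ and $z$. A core is specified by $X_{j+2}$, and its span is $I(X_{j+2})$. Two cores are adjacent if their nodes $X_{j+1}$ differ.

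\paragraph{The coordinate $a$.}
We first show that if step $j$ is useful, then
\begin{equation}\label{eq:slope}
|a-a^*|\le\eps\dist(a,\partial J(X_j))
\end{equation}
for some $a^*$ in a list of at most $2R^{18}$ numbers that depends only on $X_j$.

Suppose that the endpoint of $J(X_j)$ nearest to $a$ is the left one, at distance $d$; the other case is symmetric. For each cell satisfying (R3), fix a line in a crossing cell of smaller slopes. Let $z_1$ be the line fixed for the cell of $z$ in $X_{j+2}$, and let $t_1$ be the midpoint of $I(X_{j+2})$. Define $z_2$ and $t_2$ in the same way from the second flag in the definition of a useful step. By (R2) and (T1), both intervals have length at most $\eps|t_1-t_2|$. The line $z_i$ crosses $z$ over the corresponding interval, and its slope lies in $[a-d,a)$. Hence $|z_i(t_i)-z(t_i)|\le\eps d|t_1-t_2|/2$, and~\eqref{eq:slope} holds with
\[
a^*=\frac{z_1(t_1)-z_2(t_2)}{t_1-t_2}.
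\]
This number is determined by the choice of endpoint and two nodes at depth $j+3$ below $X_j$, as required.

A class now consists of the flags with a given $X_{j-1}$. A core is specified by $X_j$ and $a^*$. Its span has center $a^*$ and radius $2\eps\dist(a^*,\partial J(X_j))$. Two cores are adjacent if their nodes $X_j$ come from crossing cells of $X_{j-1}$. Their ranges $J(X_j)$ are then disjoint.

\medskip
Both structures have the following properties.
\begin{enumerate}
\item[(C1)] A class has at most $M$ cores. Any two classes for the same coordinate, even at different steps, are nested or disjoint.
\item[(C2)] If the spans of two adjacent cores are at distance $d$, both have length at most $8\eps d$.
\item[(C3)] Pairwise non-adjacent cores of a class $H$ have total mass at most $\eps\nu(H)$.
\end{enumerate}
Only (C3) needs comment. For $t$, such cores lie in a single child, which has conditional mass at most $R^{-\beta/4}$ because step $j$ is active. For $a$, they come from a non-crossing family of cells. By Lemma~\ref{lem:step}(ii) and (R1) at step $j-1$, their conditional mass is at most $R^{-\kappa'/2}$.

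\subsection{Selecting dyadic intervals}

A \emph{random grid} on $\RR$ is a nested system of partitions into half-open intervals, one for each length $2^i$ with $i\in\mathbb Z$, in which each partition is uniformly shifted. An interval of length $\ell$ lies in a grid interval of length at most $B\ell$ with probability at least $1-2/B$.

Given a finite measure on $\RR$, call the half of a grid interval with smaller mass its \emph{light half}, taking the left half in case of a tie. For $x\ne x'$, write $x\prec x'$ if $x$ lies in the light half of the smallest grid interval containing both. This is a lexicographic order, and so a linear order.

We put random grids on the $t$-axis and the $a$-axis, and use the marginals of $\nu$ as the measures. A grid interval $U$ is \emph{balanced} if both its halves have mass at least $\max(M^{-3D},\nu(U)/K)$. Passing to a half of a balanced interval multiplies the mass by at most $1-1/K$. Therefore
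\begin{equation}\label{eq:balanced}
\text{each point lies in at most $K'D$ balanced intervals, where $K'=4K\ln M$.}
\end{equation}

\begin{lemma}\label{lem:select}
The grids can be fixed so that at all useful steps $j$, with an expected number $O(\eps D)$ of exceptions, the flag \emph{selects} balanced intervals $T_j$ on the $t$-axis and $A_j$ on the $a$-axis with the following properties.
\begin{enumerate}
\item[(S1)] Each selected interval $U$ is the smallest grid interval containing the span of the flag's core and the span of an adjacent core, called the \emph{partner}. Both cores have mass at least $\nu(H)/K$, where $H$ is their class. Their spans are at distance at least $|U|/K$.
\item[(S2)] $I(X_{j+2})\subset T_j\subset I(X_{j-1})$.
\item[(S3)] No flag selects the same interval more than $g+1$ times.
\end{enumerate}
\end{lemma}

\begin{proof}
Discard a core if its mass is less than $\nu(H)/K$, or if its span, of length $\ell$, lies in no grid interval of length at most $\ell/(20\eps)$. Discard all cores of a class if some two adjacent spans, at distance $d$, lie in no common grid interval of length at most $Kd$. The expected mass discarded at each step is $O(\eps+M^2/K)=O(\eps)$. By (C2), the spans of two remaining adjacent cores lie in disjoint grid intervals.

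Order the remaining cores of a class by applying $\prec$ to the midpoints of their spans. Each core chooses a later adjacent core as its partner, if there is one. The cores without a partner are pairwise non-adjacent, and we discard them using (C3). This defines intervals satisfying (S1). Moreover, the span of the flag's own core lies in the light half of the selected interval.

The first inclusion in (S2) is automatic. By (R2) at step $j-1$, with probability $1-O(\eps)$ the interval $I(X_j)$ lies in a grid interval contained in $I(X_{j-1})$. This gives the second inclusion, and we discard the other cases. For $j'\ge j+2$ the interval $T_{j'}$ lies in a half of $T_j$, which proves (S3) for $t$.

For (S3) on the $a$-axis, fix a number $a_0$. In any node, the cells whose range of slopes contains $a_0$ form a non-crossing family. So, given $X_j$, the probability that step $j$ is useful and $a_0\in J(X_{j+g})$ is at most $R^{-\kappa'g/2}\le R^{-50}$, by Lemma~\ref{lem:step}(ii) and (R1). Given $X_j$, there are at most $M$ possibilities for $A_j$. We may therefore discard the cases in which $J(X_{j+g})$ contains the midpoint of $A_j$. For $j'>j+g$, the midpoint of $A_{j'}$ lies between two slopes of $X_{j'-1}$, and hence in $J(X_{j+g})$. Thus $A_{j'}\ne A_j$.

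It remains to discard unbalanced intervals. On each axis there are at most $M^{2D}$ different spans. So, except with probability $M^{-D}$, all spans containing the coordinate of the flag have mass at least $M^{-3D}$. For such a flag, list its distinct selected intervals $U$ by decreasing length. Each lies in the light half of the previous one. The product of the ratios $\nu(U)/\nu(\text{light half of }U)$ is therefore at most $M^{3D}$, and at most $3D\ln M/\ln K$ of the intervals are unbalanced. By (S3), they account for at most $\eps D$ steps if $K$ is large. Finally, fix grids for which the expected loss is $O(\eps D)$.
\end{proof}

\section{Vertical flatness}\label{sec:flat}

For a line $z$, grid intervals $A$ and $T$, and $\rho>0$, put
\[
m_z(A,T,\rho)=\nu\{(t',z'):a'\in A,\ t'\in T,\ |z'(t')-z(t')|\le\rho\},
\]
where $a'$ is the slope of $z'$. Let $C=R^{6G}M$. We say that $(A,T)$ is \emph{flat} for the flag $(t,z)$ if
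\begin{equation}\label{eq:flat}
m_z\big(A,T,|A||T|\big)\le\frac{C_0}{s}\,m_z\big(A,T,s|A||T|\big)\qquad\text{for all }1\le s\le C.
\end{equation}
Here $C_0$ is an absolute constant, supplied by Lemma~\ref{lem:holonomy}. We will show that most selected pairs are flat.

\subsection{Line boxes and point boxes}

Let $Q\ge128K^2$ and $\Lambda$ be powers of two, and put a random grid on the $y$-axis. Fix $A$ and $T$, with left endpoints $a_A$ and $t_T$, and put $\sigma=|A||T|$. For a flag with $a\in A$ and $t\in T$, its \emph{digits} $p$ and $q$ are the numbers
\[
\tilde t=(t-t_T)/|T|\qquad\text{and}\qquad\tilde a=(a-a_A)/|A|,
\]
rounded down to multiples of $1/Q$. We also write $p$ or $q$ for the event that the digit takes this value. We partition these flags in two ways.

\begin{itemize}
\item A \emph{line box} is specified by the grid interval of length $\Lambda\sigma$ containing $z(t_T)$. Its \emph{atoms} are specified by the digit $q$ and the grid interval of length $\sigma/Q$ containing $z(t_T)$.
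\item A \emph{point box} is specified by the grid interval of length $\Lambda\sigma$ containing $z(t)-a_At$. Its atoms are specified by the digit $p$ and the grid interval of length $\sigma/Q$ containing $z(t)-a_At$.
\end{itemize}

A line box $F$ is \emph{stable} if, for each digit $p$ and each union $U$ of its atoms,
\[
|\nu(U\cap p)-\nu(p\mid F)\nu(U)|\le\zeta\nu(F).
\]
Stability of a point box is defined in the same way, with $q$ in place of $p$. A flag selects up to $D^2$ pairs $(A,T)$. The next lemma shows that the expected number of them with an unstable box is only linear in $D$.

\begin{lemma}\label{lem:stable}
The total mass of the unstable boxes, summed over all pairs of balanced intervals, is at most $2K'D\log_2(\Lambda Q)/\zeta^2$.
\end{lemma}

\begin{proof}
Fix $T$. Let $\mathcal F_u$ be the partition of $\{t\in T\}$ into the line boxes with $|A|=2^{-u}$, and let $\mathcal F_u^+$ be the partition into their atoms. The $\mathcal F_u$ form a filtration, and $\mathcal F_{u+\ell}$ refines $\mathcal F_u^+$ for $\ell=\log_2(\Lambda Q)$. By orthogonality of martingale increments,
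\[
\sum_p\sum_u\big\|\EE(\mathbf 1_p\mid\mathcal F_u^+)-\EE(\mathbf 1_p\mid\mathcal F_u)\big\|_2^2\le\ell\sum_p\|\mathbf 1_p\|_2^2=\ell\,\nu(t\in T).
\]
By the Cauchy--Schwarz inequality, an unstable box $F$ contributes at least $\zeta^2\nu(F)$ to the left side. Sum over balanced $T$ and use~\eqref{eq:balanced}. For point boxes, fix $A$ and let $|T|$ decrease.
\end{proof}

\subsection{Stable boxes are flat}

We use the normalized heights
\[
\tilde b=z(t_T)/\sigma,\qquad\tilde y=\big(z(t)-a_A(t-t_T)\big)/\sigma=\tilde b+\tilde a\tilde t.
\]
A line box corresponds to an interval of values of $\tilde b$, and a point box to an interval of values of $\tilde y$. Both intervals have length $\Lambda$.

\begin{lemma}\label{lem:holonomy}
Let a flag with $\tilde b=b_0$ lie in the line box $F$ and the point box $P$ of $(A,T)$. Suppose that
\begin{enumerate}
\item[(a)] $F$ and $P$ are stable;
\item[(b)] the intervals corresponding to $F$ and $P$ both contain $[b_0-2C,b_0+2C]$;
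\item[(c)] in each of the two boxes, the atom of the flag has relative mass at least $\sqrt\zeta$;
\item[(d)] there are digits $p,p'$ of conditional probability at least $\lambda$ in $F$, and digits $q,q'$ of conditional probability at least $\lambda$ in $P$, with $|p-p'|,|q-q'|\ge1/(2K)$.
\end{enumerate}
Then $(A,T)$ is flat for this flag.
\end{lemma}

\begin{proof}
All events below are restricted to $a\in A$ and $t\in T$. Write $m(s)=m_z(A,T,s\sigma)$ and $e=\zeta(\nu(F)+\nu(P))/\lambda^2$. Both atoms of the flag are counted by $m(1)$, so (c) gives
\begin{equation}\label{eq:error}
e\le2\sqrt\zeta\,\lambda^{-2}m(1).
\end{equation}
Define measures on $\RR$ by
\[
\mu_q(E)=\frac{\nu(q,\ \tilde b\in E)}{\nu(q\mid P)},\qquad
\tau_p(E)=\frac{\nu(p,\ \tilde y\in E)}{\nu(p\mid F)},
\]
and likewise for $q'$ and $p'$. Let $\gamma=\nu(p\mid F)\nu(q\mid P)\ge\lambda^2$. If $E$ is a union of the intervals of length $1/Q$ that define the atoms of the relevant box, stability gives
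\[
|\nu(p,q,\ \tilde b\in E)-\gamma\mu_q(E)|\le\zeta\nu(F),\qquad
|\nu(p,q,\ \tilde y\in E)-\gamma\tau_p(E)|\le\zeta\nu(P).
\]
Flags with digits $p,q$ satisfy $0\le\tilde y-\tilde b-pq\le2/Q$. For an interval $E$, let $E^+$ be its $4/Q$-neighborhood. Rounding intervals outwards, we get
\[
\mu_q(E)\le\tau_p(E^++pq)+e,\qquad\tau_p(E)\le\mu_q(E^+-pq)+e.
\]
These inequalities hold for all four pairs of digits. By (b), they apply to every interval used below.

Apply them along the cycle $\mu_q,\tau_p,\mu_{q'},\tau_{p'},\mu_q$. The total translation is
\[
h=pq-pq'+p'q'-p'q=(p-p')(q-q').
\]
Exchanging $p$ and $p'$ if necessary, we have $1/(4K^2)\le h\le1$. The total enlargement is $16/Q\le h/2$. So for $x,x'\in[b_0-C,b_0+C]$ with $x'\ge x+h/2$,
\[
\mu_q([x,x'])\le\mu_q([x+h/2,x'+3h/2])+4e.
\]
Cancelling the common part gives
\begin{equation}\label{eq:windows}
\mu_q\big([x,x+h/2)\big)\le\mu_q\big((x',x'+3h/2]\big)+4e.
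\end{equation}

Let $20\le s\le C$. Cover $[b_0-4,b_0+4]$ by $O(1/h)$ intervals of length $h/2$. For each of them, average~\eqref{eq:windows} over $\Omega(s/h)$ disjoint intervals of length $3h/2$ in $(b_0+5,b_0+s/2]$. This yields
\[
\mu_q([b_0-4,b_0+4])\le O(1/s)\,\mu_q([b_0,b_0+s/2])+O(e/h).
\]
Since $0\le\tilde y-\tilde b\le1$, the stability of $P$, applied to sets of the form $\{\tilde y\in E\}$, also gives
\[
m(1)\le\mu_q([b_0-4,b_0+4])+e,\qquad\mu_q([b_0,b_0+s/2])\le m(s)+e.
\]
Hence $m(1)\le O(1/s)m(s)+O(K^2e)$, with absolute constants. By~\eqref{eq:error}, the last term is at most $m(1)/2$ if $\zeta$ is small. This proves~\eqref{eq:flat} for $s\ge20$. For smaller $s$ it holds as soon as $C_0\ge20$.
\end{proof}

\begin{lemma}\label{lem:mostflat}
We can fix the grid on the $y$-axis, and discard an expected number $O(\eps D)$ of further selections, so that the following holds. The expected number of pairs of steps $i,j$ with $j\ge i+3$, for which $T_i$ and $A_j$ are selected but $(A_j,T_i)$ is not flat, is at most $\eps D^2$.
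\end{lemma}

\begin{proof}
We first arrange condition (d), for an arbitrary grid. For a balanced $T$ and a digit $p$, let $B(T,p)$ be the set of flags with digit $p$ that lie, for some $A$, in a line box $F$ of $(A,T)$ with $\nu(p\mid F)<\lambda$. These boxes are nested or disjoint, so $\nu(B(T,p))\le\lambda\nu(t\in T)$.

Discard a selection of $T$ made in a class $H$ if $\nu(H\cap B(T,p))\ge\nu(H)/(KQ)$ for some $p$. By (C1), for given $T$ and $p$ the union of these classes has mass at most $KQ\lambda\nu(t\in T)$. By (S3) and~\eqref{eq:balanced}, the expected number of discarded selections is at most $(g+1)KQ^2\lambda K'D\le\eps D$. Do the same for the intervals $A$, using point boxes and the digits $q$.

Now suppose that $T=T_i$ and $A=A_j$ remain selected by $(t,z)$, with $j\ge i+3$. Let $F$ and $P$ be the boxes of this flag. By (S1), each of the two cores defining $T$ has a subset of mass at least $\nu(H)/(KQ)$ on which the digit is constant. The two digits $p,p'$ differ by at least $1/K-1/Q\ge1/(2K)$. All flags in these cores have the line $z$, so they lie in $F$. Since the selection was not discarded, $\nu(p\mid F)$ and $\nu(p'\mid F)$ are at least $\lambda$.

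The two cores defining $A$ lie in $X_{j-1}$, and $I(X_{j-1})\subset T$ by (S2). Every line of one core crosses every line of the other over $I(X_{j-1})$, and all their slopes lie in $A$. Hence their flags $(t',z')$ satisfy
\begin{equation}\label{eq:close}
|z'(t')-z(t')|\le\sigma\ \text{ in the partner},\qquad|z'(t')-z(t')|\le2\sigma\ \text{ in the flag's own core}.
\end{equation}
If (b) holds, both cores therefore lie in $P$, and we obtain $q$ and $q'$ as before. Thus (b) implies (d).

It remains to count the failures of (a), (b) and (c). For a given flag and pair, (b) fails with probability $O(C/\Lambda)$ over the choice of the grid. A box has at most $\Lambda Q^2$ atoms, so for a given $(A,T)$ condition (c) fails on a set of mass at most $2\Lambda Q^2\sqrt\zeta\,\nu(a\in A,t\in T)$. By (S3), \eqref{eq:balanced} and Lemma~\ref{lem:stable}, for some grid the expected number of non-flat pairs is at most
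\[
O(C/\Lambda)D^2+2(g+1)^2\Big(\Lambda Q^2\sqrt\zeta\,(K'D)^2+K'D\log_2(\Lambda Q)/\zeta^2\Big).
\]
This is at most $\eps D^2$ when $\Lambda$, $\zeta$ and $D$ are chosen in that order.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Put $\delta=\sqrt\eps$. By Markov's inequality there is an event $\mathcal E_1\subset\mathcal E_0$ of probability at least $\beta/48$ on which only $O(\eps D)$ useful steps lack a selection, and only $O(\eps D^2)$ pairs in Lemma~\ref{lem:mostflat} are not flat.

Consider a flag $(t,z)$ in $\mathcal E_1$. All but an $O(\eps)$ fraction of its blocks contain $\Omega(G)$ steps at which both intervals are selected. In particular, there are $\Omega(\delta D)$ such steps among the last $\delta D$. One of these, say $j$, belongs to only $O(\delta D)$ non-flat pairs $(A_j,T_i)$ with $i\le j-3$. Put $A=A_j$.

All but an $O(\delta)$ fraction of the blocks contain a step $i\le j-3$, not among the first three of its block, for which $(A,T_i)$ is flat. Choose one such step in each of these blocks. Call the chosen steps $i_1<\dots<i_N$, and write $U_n=T_{i_n}$. Then $N\le D/G$, both $i_1$ and $D-i_N$ are $O(\delta D)$, and $U_1\supset\dots\supset U_N$ by (S2).

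Let $m_n=m_z(A,U_n,|A||U_n|)$, and for $n<N$ put
\[
s_n=\min\Big(C,\frac{|U_n|}{|U_{n+1}|}\Big),\qquad
\pi_n=\frac{m_z(A,U_{n+1},|A||U_n|)}{m_z(A,U_n,|A||U_n|)}.
\]
Flatness of $(A,U_{n+1})$ gives $m_{n+1}\le C_0\pi_nm_n/s_n$. By~\eqref{eq:close}, $m_N$ counts the whole partner core that defines $A$, so $m_N\ge\nu(X_{j-1})/K\ge\nu(X_D)/K$. Since $m_1\le1$,
\begin{equation}\label{eq:product}
\nu(X_D)\le K\,C_0^N\prod_{n<N}\pi_n\prod_{n<N}s_n^{-1}.
\end{equation}

We compare the first product with $\nu(X_D\mid z)$ and the second with $\nu(X_D)$. For a node $X$ at depth $D$, let $W_1(X,z)$ be the maximum of $\prod\pi_n$ over the flags of $\mathcal E_1$ with node $X$ and line $z$. Let $W_2(X)$ be the maximum of $\prod s_n^{-1}$ over the flags of $\mathcal E_1$ with node $X$. Empty maxima are zero. We claim that
\begin{equation}\label{eq:sums}
\sum_XW_1(X,z)\le R^{O(\delta D)}\quad\text{for every }z,\qquad\qquad\sum_XW_2(X)\le R^{O(\delta D)}.
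\end{equation}
In both cases we sum over all possible choices of the data above. There are at most $2^D\le R^{\delta D}$ choices of the steps $i_n$, so we may fix them. Write $Y_n=X_{i_n-1}$. We have $U_n\subset I(Y_n)$. Given $Y_n$, there are at most $R^{18}\le M$ possibilities for $U_n$, since it is determined by two nodes three levels below $Y_n$. There are $R^{O(\delta D)}$ choices of $(Y_1,U_1)$, and $R^{O(\delta D)}$ choices of $X$ given $Y_N$.

\paragraph{The sum of $W_1$.}
Fix $z$. By~\eqref{eq:balanced} there are at most $K'D$ choices of $A$. By (T1), each point lies in at most $M$ of the possible intervals $U_{n+1}$. Given $z$, $A$ and $U_n$, the number $\pi_n$ is the mass of $U_{n+1}$ under a fixed probability measure. Its sum over all possible $U_{n+1}$ is therefore at most $M$. Finally, $z$ and $U_N$ determine $Y_N$, again by (T1). Since $M^N\le M^{D/G}\le R^{\delta D}$, the first bound in~\eqref{eq:sums} follows.

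\paragraph{The sum of $W_2$.}
Fix the positions of the cells along the path. There are at most $r^{2D}\le R^{3\kappa D}\le R^{\delta D}$ ways to do so. Given $(Y_n,U_n)$, we sum $1/s_n$ over the choices of $(Y_{n+1},U_{n+1})$.

For each power of two $s\le C$ there are $s$ grid intervals $U_{n+1}\subset U_n$ of length $|U_n|/s$, and each determines $Y_{n+1}$ by (T2). These choices contribute at most $1+\log_2C$. The other choices have $s_n=C$, and there are at most $R^{3(i_{n+1}-i_n)}M$ of them. If $u_n$ blocks are skipped between $i_n$ and $i_{n+1}$, then $i_{n+1}-i_n\le(u_n+2)G$, so they contribute at most $R^{3Gu_n}$. We have $G\sum u_n=O(\delta D)$. Also $(2+\log_2C)^{D/G}\le R^{\delta D}$ for large $G$, because $\log C$ grows linearly in $G$. This proves the second bound in~\eqref{eq:sums}.

\medskip
By~\eqref{eq:sums}, the ratios $W_1(X_D,z)/\nu(X_D\mid z)$ and $W_2(X_D)/\nu(X_D)$ both have expectation at most $R^{O(\delta D)}$. Since $\nu(\mathcal E_1)\ge\beta/48$, both are at most $R^{O(\delta D)}$ for some flag in $\mathcal E_1$. For this flag, \eqref{eq:product} gives
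\[
\nu(X_D)\le R^{O(\delta D)}\,\nu(X_D\mid z)\,\nu(X_D).
\]
Thus $\nu(X_D\mid z)\ge R^{-O(\delta D)}$. The implicit constants here and in~\eqref{eq:active} depend only on $\beta$, so the two bounds are contradictory when $\eps$ is small. Hence $\alpha\le1$. \hfill$\Box$

\section{Levels, $k$-sets and segments}

By Theorem~\ref{thm:main}, every instance of cost at most $c$ satisfies
\begin{equation}\label{eq:final}
V_w(X)=O_\eps\big(cw(c/w)^\eps\big)\qquad\text{for }1\le w\le c\text{ and every }\eps>0.
\end{equation}

\begin{proof}[Proof of Theorems~\ref{thm:level} and~\ref{thm:thick}]
Take an instance with a constant function $k$ and an interval containing the abscissae of all vertices. Its cost is $n$, and Theorem~\ref{thm:thick} follows from~\eqref{eq:final}.

The vertices of the $k$-level are $2$-vertices of this instance. Apply Lemma~\ref{lem:cut} with $S'=S$ and $w=k+2$. An arrangement of $n$ lines has $O(n\ell)$ vertices of level at most $\ell$, for $\ell\ge1$~\cite{AG}. Hence $v=O(nw)$, and we obtain $O(n/w)$ restrictions of cost $O(w)$. By~\eqref{eq:final}, each has $O_\eps(w^{1+\eps})$ $2$-vertices.
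\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ksets}]
A small perturbation destroys no $k$-set, and it preserves the halving lines if no three points are collinear. So assume general position, and replace each point $(a,b)$ by the line $at+b$. A $k$-set becomes the set of the lowest $k$ or the highest $k$ lines at some $t$. The lowest $k$ lines change only at vertices of the $k$-level, and the highest $k$ lines are handled by reflection. Halving lines correspond to vertices of level $(n-2)/2$. Now apply Theorem~\ref{thm:level}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:segments}]
A level has $O(n)$ discontinuities, so it suffices to count the crossings of a given level. Fix a large constant $R$. Let $h(m)$ be the maximum, over all $k$, of the number of crossings of level $k$ in an open vertical slab that meets at most $m$ segments and contains at most $m/R$ endpoints.

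Let $m\ge R$, and let $S$ be the set of lines supporting the segments that span the slab. Apply Lemma~\ref{lem:cut} to $S$, with the constant function $k'=\min(k,|S|)$ and with $w=3m/R$. By~\eqref{eq:final} we get $O_\eps(R^{1+\eps})$ subslabs, in each of which at most $39m/R$ spanning segments are retained. A crossing of level $k$ has between $k'-m/R$ and $k'$ lines of $S$ below it. So a spanning segment that is not retained passes below all these crossings in the subslab, or above all of them. We delete it and adjust $k$ accordingly.

With $O(R)$ further cuts, each subslab contains at most $m/R^2$ endpoints. Thus $h(m)\le O_\eps(R^{1+\eps})\,h(40m/R)$, which gives $h(m)=O_\eps(m^{1+2\eps})$ for large $R$. Finally, the plane can be cut into $O(R)$ slabs with at most $n/R$ endpoints each.
\end{proof}

\subsection{Discussion}

The proof gives no explicit rate for the $o(1)$ in the bound $n^{1+o(1)}$. It also uses straightness in three places: in Lemma~\ref{lem:lacunary}, in~\eqref{eq:slope}, and throughout Section~\ref{sec:flat}, where the height separating two lines is the product of a slope and a length. It therefore does not apply to pseudo-segments, and cannot be combined directly with the cutting theorem of~\cite{SZ}. We leave open whether levels of algebraic curves of bounded degree also have complexity $n^{1+o(1)}$.

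\appendix
\section{Accumulating intervals: Proof of Lemma~\ref{lem:lacunary}}\label{app}

After a translation and a reflection, and losing a factor of two, we may assume that $t_0=0$ and that all the intervals lie in $(0,\infty)$. For each interval $I$, fix $N$ lines that cross pairwise over it. Any two of them, $at+b$ and $a't+b'$, satisfy $|b-b'|/|a-a'|\in I$.

Put $B=8N^2$ and $I^*=[\inf I/B,\,B\sup I]$. Since $\sup I\ge(1+\eps)\inf I$, we can keep an $\Omega_{N,\eps}(1)$ fraction of the intervals so that the sets $I^*$ are disjoint.

Put random grids on the $a$-axis and the $b$-axis. For two lines, let $d_a$ and $d_b$ be the lengths of the smallest grid intervals containing their slopes and their intercepts, respectively. For a given $I$, with probability at least $1/2$ all these lengths, for its $N$ lines, are within a factor $B$ of the true distances. Fix grids for which this holds for half of the intervals, and keep those. Then $d_b/d_a\in I^*$ for any two of the lines fixed for $I$, so this ratio determines $I$.

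Define light halves and the order $\prec$ on both axes as in Section~\ref{sec:random}, using the counting measure on $Z$. A line \emph{owns} a length on an axis if its coordinate lies in the light half of a grid interval of that length. It owns at most $\log_2n$ lengths on each axis. Of any two lines, the one that is earlier on the $a$-axis owns $d_a$, and the one that is earlier on the $b$-axis owns $d_b$.

Call $I$ \emph{special} if $s/u\in I^*$, where some single line owns $u$ on the $a$-axis and $s$ on the $b$-axis. There are at most $n\log_2^2n$ special intervals. For any other interval, the two orders on its $N$ lines are opposite. List these lines as $z_1,z_2,\dots$ in their order on the $a$-axis. Then for $i<j$, the line $z_i$ owns $d_a(z_i,z_j)$ and the line $z_j$ owns $d_b(z_i,z_j)$.

Let $d$ be $d_a$ or $d_b$, and let $i<j<l$. The lengths $d(z_i,z_j)$ and $d(z_j,z_l)$ are different, because $z_j$ lies in the light half of exactly one of the two grid intervals concerned. The larger of them equals $d(z_i,z_l)$. Fix $h\ge2$ with $1/(h-1)<\kappa$. If $N$ is large in terms of $h$, Ramsey's theorem for triples gives a subsequence $z_1,\dots,z_{h+1}$ on which each of $d_a$ and $d_b$ is of one of two kinds. In the \emph{first kind}, $d(z_i,z_j)$ for $i<j$ depends only on $i$ and decreases with $i$. In the \emph{second kind}, it depends only on $j$ and increases with $j$. Write $u$ for the values of $d_a$ and $s$ for those of $d_b$, indexed accordingly.

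The two kinds must agree. If $d_a$ is of the first kind and $d_b$ of the second, then $z_2$ owns $u_2$ and $s_2$, and $s_2/u_1\le s_2/u_2\le s_3/u_2$. The outer ratios lie in $I^*$, so $I$ is special. If $d_a$ is of the second kind and $d_b$ of the first, then $z_2$ owns $u_3$ and $s_1$. Their ratio is that of the pair $z_1,z_3$, so again $I$ is special.

Suppose that both are of the first kind for $m$ intervals. Choose one of these intervals uniformly at random, and let $\mathrm H$ denote Shannon entropy. For $1\le i\le h$, the line $z_i$ owns $u_i$ and $s_1,\dots,s_{i-1}$. So the tuple $(s_1,\dots,s_{i-1},u_i)$ takes at most $n'=n\log_2^hn$ values. On the other hand, $s_i/u_i$ determines the interval. Hence
\[
\mathrm H(s_i\mid s_1,\dots,s_{i-1})\ge\mathrm H(s_i\mid s_1,\dots,s_{i-1},u_i)\ge\log m-\log n'.
\]
Summing over $i$ gives $\log m\ge h(\log m-\log n')$, and so $m\le(n')^{h/(h-1)}=O_\kappa(n^{1+\kappa})$. The case in which both are of the second kind follows by reversing the list and exchanging the two axes. \hfill$\Box$

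\end{document}
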